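\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[Fluctuations in high dimension]{Vanishing of the fluctuation exponent in high-dimensional first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

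\begin{abstract}
We study the error term in the shape theorem for i.i.d.\ first-passage percolation on $\Z^d$ and for the chemical distance in supercritical Bernoulli percolation. We prove that for every $\chi>0$, in all sufficiently large dimensions, the travel time from $0$ to $z$ differs from the time constant $\mu(z)$ by $O(|z|^\chi)$. Thus the fluctuation exponent tends to $0$ as $d\to\infty$. The result holds in every direction, and nothing is assumed about the limit shape. It locates the territories of two competing infections with the same precision.
\end{abstract}

\maketitle

\section{Introduction}

In the two-type competition model, two infections leave two sites of $\Z^d$ and cross each edge in a random time. Every site keeps the type that reaches it first. H\"aggstr\"om and Pemantle \cite{HP} proved, for exponential times on $\Z^2$, that both infections can grow without bound. Garet and Marchand \cite{GM05} and Hoffman \cite{Ho} extended this to all dimensions and to general passage times, and \cite{GM05} also covers the infinite cluster of Bernoulli percolation. These extensions rest on the first-order approximation of the travel time $T(x,y)$ by a norm $\mu(y-x)$. At this order, the territories of two distant sources are their Voronoi cells for $\mu$. To say more, one must control the error in the approximation, which has two parts:
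\begin{itemize}
\item the random fluctuation $T(0,z)-\E T(0,z)$,
\item the non-random fluctuation $\E T(0,z)-\mu(z)$.
\end{itemize}
Both are believed to be of order $|z|^{\chi(d)}$, with $\chi(2)=1/3$. It is a long-standing question whether $\chi(d)$ tends to $0$ as $d\to\infty$; see \cite[Section 3]{ADH}.

The bounds in the literature for $\Z^d$ have exponent $1/2$ in every dimension. Kesten \cite{Ke} showed that the variance is $O(|z|)$. Benjamini, Kalai and Schramm \cite{BKS} gained a factor $\log|z|$, a result extended to general weights in \cite{DHS} and to the chemical distance in \cite{De}. The non-random part is $O(|z|^{1/2}\log|z|)$ by \cite{Al,GM10}. Recently, Basu, Sidoravicius and Sly \cite{BSS}, and then Armstrong and Bou-Rabee \cite{AB}, obtained an exponent $1/2-\epsilon$ for rotationally invariant continuum models, whose limit shape is a Euclidean ball.

This paper answers the question for the lattice model. Theorem~\ref{main} says that both fluctuations are $O(|z|^\chi)$ as soon as $d\ge d_0(\chi)$, where $d_0$ does not depend on the law of the passage times.

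The proof is an induction on scales, as in \cite{BSS,AB}. Since the limit shape is unknown, the error allowed for a vector has to depend on the local geometry of $\mu$. We measure this geometry by the volume of a Macbeath region \cite{Ma}. The induction is set up in Section~3, and Section~4 turns its hypothesis into uniform estimates.

The key step is Section~5, where the dimension enters. Suppose that a geodesic is rigid, in the sense that all nearly optimal paths must meet it in many places. Then its position in a slab is almost determined by the passage times of that slab. Look at two such slabs modulo translations, and try to guess where they lie. By the sharp form of Young's inequality, observing two more slabs between them improves the guess by an entropy proportional to $d$. But a geodesic is determined by its endpoints and its environment, so the intermediate slabs bring almost no information. This is a contradiction for large $d$.

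So geodesics have many disjoint competitors. That such ``multiple valleys'' go together with small fluctuations is a principle of Chatterjee \cite{Ch}. In Section~6 we obtain the implication we need from the van den Berg--Kesten inequality. Section~7 closes the induction, using the convex hull method of Alexander \cite{Al} for the mean. The last section returns to the competition model.

We first recall the estimates from which the induction starts.

\section{Reminder on the speed of convergence}

\subsection*{Assumptions}
The edges of $\Z^d$ carry i.i.d.\ passage times $(t_e)$ with law $\nu$. We suppose that one of the following holds:
\begin{itemize}
\item[(A)] $\nu$ is a law on $[0,\infty)$ with an exponential moment, and $\nu(\{0\})<p_c(d)$;
\item[(B)] $\nu=p\delta_1+(1-p)\delta_\infty$ with $p>p_c(d)$.
\end{itemize}

\subsection*{The travel time}
In case (A), $T(x,y)$ is the infimum of the times of the paths from $x$ to $y$. In case (B), it is the chemical distance between the points $x^*,y^*$ of the infinite cluster closest to $x,y$, ties being broken in a translation-invariant way. For $x,y\in\R^d$ we set
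$$T(x,y)=\int_{[0,1)^d}T(\lfloor x+u\rfloor,\lfloor y+u\rfloor)\,du .$$
This is a continuous pseudo-metric which extends $T$. The mean $g(w)=\E T(x,x+w)$ does not depend on $x$ and is subadditive.

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_\kappa$ for the norm of $L^\kappa(\P)$. The next lemma follows from \cite{Ke,Al} in case (A), and from \cite[Theorem 1.2 and Section 2]{GM10} in case (B).

\begin{lemma}\label{known}
There is a norm $\mu\le g$ such that, for every $\kappa\ge1$ and uniformly in $x,w$,
$$\|T(x,x+w)-\mu(w)\|_\kappa=O\big(\min(|w|,|w|^{0.55})\big).$$
\end{lemma}

At scale $n$ it is convenient to have bounded weights without atoms. Let $b=(\log n)^3$ and $\tau_e=\min(t_e,b)+n^{-4d}U_e$, where the $U_e$ are independent and uniform on $[0,1]$. Let $T_n$ be the travel time for $(\tau_e)$, extended to $\R^d$ as above. Its geodesics almost surely exist and are unique.

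\begin{lemma}\label{approx}
For every $\kappa$, with probability $1-O(n^{-\kappa})$, all $x,y\in[-n^2,n^2]^d$ satisfy
$$|T_n(x,y)-T(x,y)|\le(\log n)^6,\qquad |T(x,y)-\mu(y-x)|\le n^{0.01}(1+|y-x|)^{0.55}.$$
\end{lemma}

\begin{proof}
The second bound holds in the larger box $[-n^3,n^3]^d$, by Lemma~\ref{known} and a union bound. In case (A), we may also suppose that all times in this box are at most $b$. Optimal paths then stay in the box, and the first bound follows.

In case (B), let $L=(\log n)^2$. By the exponential estimates of \cite[Section 2]{GM10}, we may suppose that in the larger box finite clusters have diameter at most $L$, that $|x-x^*|\le L$, and that $T(x,y)=O(|x-y|+L)$. Then $T_n\le T+O(bL)$. Conversely, an excursion of a $T_n$-geodesic away from the infinite cluster which uses $j\ge1$ closed edges joins points at distance $O(jL)$. It can be replaced by an open path of length $O(jL)\le jb$. The initial and final portions are treated in the same way, at an extra cost $O(L)$.
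\end{proof}

\subsection*{Three classical inequalities}
\emph{The BK inequality} \cite{BK,AGH}. Consider independent weights and two events of the form ``some set of a given countable family of finite sets of edges has total weight at most its prescribed threshold''. The probability that they are witnessed by disjoint sets is at most the product of their probabilities.

\emph{Rosenthal's inequality.} Let $f$ be a function of independent blocks, and let $\E_i$ integrate out the $i$-th block. Put $D_i=f-\E_if$ and $v_i=(\E_iD_i^2)^{1/2}$. The martingale inequality of \cite{Hi} and Jensen's inequality give, for $\kappa\ge2$ and an absolute constant $C$,
\begin{equation}\label{rosenthal}
\|f-\E f\|_\kappa\le C\kappa\Big[\big(\textstyle\sum_i\|v_i\|_\kappa^2\big)^{1/2}+\big(\sum_i\|D_i\|_\kappa^\kappa\big)^{1/\kappa}\Big].
\end{equation}

\emph{Young's inequality.} The sharp inequality of \cite{Be} with all three exponents equal to $3/2$ has the following entropic form \cite{CC}. For random vectors $V,V'$ in $\R^m$, not necessarily independent, with finite differential entropies $\mathrm h$,
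\begin{equation}\label{young}
\mathrm h(V,V')\le\tfrac23\big[\mathrm h(V)+\mathrm h(V')+\mathrm h(V-V')\big]-\tfrac m2\log\tfrac43 .
\end{equation}

\section{Fluctuation result}

\begin{theorem}\label{main}
For every $\chi>0$ there exists $d_0$ with the following property. If $d\ge d_0$ and $\nu$ satisfies \textup{(A)} or \textup{(B)}, there exists $c<\infty$ such that
$$\forall z\in\Z^d\setminus\{0\}\quad\forall\lambda\ge1\qquad \P\big(|T(0,z)-\mu(z)|>c\lambda|z|^\chi\big)\le\lambda^{-d^2}.$$
In particular, $\Var T(0,z)=O(|z|^{2\chi})$ and $\E T(0,z)-\mu(z)=O(|z|^\chi)$.
\end{theorem}

The theorem covers Richardson's model, all bounded weights with $\nu(\{0\})<p_c(d)$, and the chemical distance in the whole supercritical phase. It does not decide whether the exponent is zero in some finite dimension.

\subsection*{The error scale}
Fix $\alpha\le1/10$ with $1/\alpha$ an integer, and set
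$$q=4d/\alpha,\qquad r=4/\alpha .$$
From now on, \emph{the constants $C,C_0,C_1,\dots$ depend only on $\alpha$}, and $d$ is large in terms of $\alpha$. The symbols $O$ and $o$ may depend on $d$, $\nu$ and on parameters chosen in terms of $d$. They never depend on the quantities $A$, $N$, $\lambda$ below.

For $N\ge1$, let $\phi(w)=\mu(w)^{4\alpha}\max(1,\mu(w)/N)^{3/5-4\alpha}$. The cutoff $N$ only serves to start the induction. If $\mu(w)=t\mu(z)$, then $\phi(w)/\phi(z)$ is at most $t^{4\alpha}$ for $t\le1$, and at most $t^{3/5}$ for $t\ge1$.

For $w\ne0$ and $\sigma>0$, let
$$B(w,\sigma)=\{u\in\R^d:\ \mu(u)\le\mu(w),\ \ \mu(w+u)+\mu(w-u)\le2\mu(w)+2\sigma\}.$$
This symmetric convex body contains $w$ and the $\mu$-ball of radius $\min(\mu(w),\sigma)$. It satisfies $B(tw,t\sigma)=tB(w,\sigma)$, and $B(w,t\sigma)\subset tB(w,\sigma)$ for $t\ge1$. Hence $\sigma^{-1}(\vol B(w,\sigma))^{\alpha/d}$ decreases continuously from $\infty$ to $0$.

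\begin{defi}
For $A>0$ and $w\neq0$, $s_A(w)$ is the unique solution $\sigma$ of
$$\sigma=A\,\phi(w)\,(\vol B(w,\sigma))^{\alpha/d},$$
and $s_A(0)=0$. When $A$ is understood, we write $s(w)=s_A(w)$ and $B(w)=B(w,s(w))$. We say that $H(A)$ holds if
$$\forall x,w\in\R^d\quad\forall\lambda\ge1\qquad\P\big(|T(x,x+w)-\mu(w)|>s_{\lambda A}(w)\big)\le\lambda^{-q^2}.$$
\end{defi}

The properties of $B(w,\sigma)$ give, for $\lambda\ge1$ and $A$ large,
\begin{gather}
\lambda s_A\le s_{\lambda A}\le\lambda^{1/(1-\alpha)}s_A,\label{scaling}\\
A\phi(w)\min(1,|w|)^\alpha=O(s_A(w)),\qquad s_A(w)=O(A\phi(w)|w|^\alpha).\label{size}
\end{gather}

For $t\ge1$, call $w$ a \emph{$t$-piece of $z$} if
$$\mu(w)\le t\mu(z)\quad\text{and}\quad\mu(w)+\mu(tz-w)\le t\mu(z)+ts(z).$$
The $t$-pieces form a convex set which contains $0$ and increases with $t$. The sum of a $t$-piece and a $t'$-piece is a $(t+t')$-piece. If $u\in B(z)$, then $z+u$ is a $2$-piece of $z$.

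\begin{lemma}\label{pieces}
If $w$ is a $t$-piece of $z$, then $s(w)\le2ts(z)$ and $B(w)\subset3tB(z)$. Moreover, whenever $B(w)\subset t'B(z)$, we have $s(w)\le t'^{\alpha}s(z)\phi(w)/\phi(z)$.
\end{lemma}

\begin{proof}
The triangle inequality gives $B(w,2ts(z))\subset B(tz,3ts(z))\subset3tB(z)$. Thus
$$A\phi(w)\big(\vol B(w,2ts(z))\big)^{\alpha/d}\le t^{3/5}(3t)^\alpha s(z)\le2ts(z),$$
which proves the first two claims. The last one follows from the definition of $s$.
\end{proof}

A \emph{tangent form} at $w$ is a linear form $\ell\le\mu$ with $\ell(w)=\mu(w)$. The function $\rho=\mu-\ell$ is then nonnegative and convex, so that
\begin{equation}\label{tangent}
\rho(w+u)\le2\eta s(w)\qquad\text{for }u\in\eta B(w),\ 0<\eta\le1 .
\end{equation}

\subsection*{The induction}
In the three statements below, $d$ is large in terms of $\alpha$ and $c$, and $A\ge A_0$, where $A_0$ may depend on $\alpha,c,d,\nu$ but not on $N$.

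\begin{prop}\label{conc}
Let $c>0$. If $H(A)$ holds, then $\|T(x,x+w)-g(w)\|_q\le d^{-c}s_A(w)$ for all $x,w$.
\end{prop}

\begin{prop}\label{mean}
Let $c>0$. If $H(A)$ holds, then $g(w)-\mu(w)\le d^{-c}s_A(w)$ for all $w$.
\end{prop}

\begin{prop}\label{tails}
$H(A)$ implies $H(A/2)$.
\end{prop}

Many vectors need no work. If $s_A(w)>|w|^{3/5}$, Lemma~\ref{known} and \eqref{size} give
\begin{equation}\label{easy}
\|T(x,x+w)-\mu(w)\|_\kappa=O(A^{-1/12})\,s_A(w).
\end{equation}
This proves the first two propositions for such $w$. With $\kappa=12q^2$ and $\lambda A/2$ in place of $A$, it gives the inequality required by $H(A/2)$ whenever $s_{\lambda A/2}(w)>|w|^{3/5}$.

In the remaining cases, \eqref{size} shows that $|w|$ is as large as we wish and that $\lambda\le|w|/2$. Let $z$ be a lattice point nearest to $w$. By Lemma~\ref{pieces}, $s(z)$ and $s(w)$ are within a factor $4$ of each other. Rounding the endpoints changes the travel time by $O(1)$ in every $L^\kappa$. So it is enough to consider $T(0,z)$, with $z\in\Z^d$ large and $s(z)\le12|w|^{3/5}$.

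\begin{proof}[Proof of Theorem~\ref{main}]
Take $5\alpha\le\chi$ and fix $N$. For $A$ large in terms of $N$, \eqref{size} shows that $s_A(w)>|w|^{3/5}$ for every $w\ne0$, so $H(A)$ follows from \eqref{easy}. Applying Proposition~\ref{tails} repeatedly, we obtain $H(A_0)$. This holds for every $N$. Choosing $N\ge\mu(z)$, we have $s_{\lambda A_0}(z)=O(\lambda|z|^{5\alpha})$ by \eqref{size}.
\end{proof}

\section{Uniform estimates and localization of geodesics}

Until the end of Section~7 we assume $H(A)$. We fix $z\in\Z^d$ with $n=|z|$ large, and $\lambda\in[1,n]$. We write $s(\cdot)=s_{\lambda A}(\cdot)$ and $s=s(z)$, and we suppose that $s\le n^{2/3}$. By \eqref{size}, all powers of $\log n$ are $o(s)$. Except in the proof of Proposition~\ref{tails}, $\lambda=1$.

The first lemma is deterministic. It adapts the argument of Garsia, Rodemich and Rumsey \cite{GRR} to the bodies $B(w)$. Let $R(x,y)=|T(x,y)-\mu(y-x)|/s(y-x)$. For a symmetric convex body $W$, let $Y_W^q$ be the average of $R^q$ over $4W\times4W$.

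\begin{lemma}\label{garsia}
If $x\in W$ and $B(w)\subset W$, then
$$|T(x,x+w)-\mu(w)|\le Cs(w)\Big(\frac{\vol W}{\vol B(w)}\Big)^{2/q}\max\big(Y_W^{1/2},Y_W\big).$$
\end{lemma}

\begin{proof}
Let $0<\eta\le1$, and let $u_1,u_2,\dots$ be independent and uniform in $\frac\eta3B(w)$. In this proof, means are taken over these vectors only. Put
$$\mathcal R=s(w)\Big(\eta+\eta^{-\alpha/2}Y_W\big(\vol W/\vol B(w)\big)^{2/q}\Big).$$

Given $x_0\in2W$ and a sign, the points $x_j=x_0\pm2^{-j}(w+u_j)$, $j\ge1$, tend to $x_0$. Up to sign, $x_j-x_{j+1}=2^{-j-1}(w+u)$ with $u\in\eta B(w)$. This is a $2$-piece of $w$, so $s(x_j-x_{j+1})\le C2^{-4\alpha j}s(w)$. The pair $(x_j,x_{j+1})$ has a density at most $(\vol(2^{-j-1}\frac\eta3B(w)))^{-2}$ on $4W\times4W$. Since $2d/q=\alpha/2$, H\"older's inequality bounds the mean of $R(x_j,x_{j+1})$ by
$$C(2^j/\eta)^{\alpha/2}\,Y_W\big(\vol W/\vol B(w)\big)^{2/q}.$$
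Summing over $j$ and using \eqref{tangent}, we find that the mean of $T(x_0,x_1)$ is at most $\mu(w)/2+C\mathcal R$.

Apply this from $x$ and from $x+w$, towards the point $x+(w+u_1)/2$. We get $T(x,x+w)\le\mu(w)+C\mathcal R$.

For the lower bound, let $x^-=x-(w+u_1)/2$ and $x^+=x+w+(w+u_2)/2$. Their difference is a $4$-piece of $w$. By H\"older's and Jensen's inequalities, the mean of $T(x^-,x^+)$ is at least $2\mu(w)-C\mathcal R$. Subtracting the means of $T(x^-,x)$ and $T(x+w,x^+)$ gives $T(x,x+w)\ge\mu(w)-C\mathcal R$. Finally, take $\eta=\min(1,Y_W^{1/2})$.
\end{proof}

\begin{lemma}\label{good}
There is a constant $C_0$ such that, with $W=100C_0B(z)$, the set $\G$ of environments $(\tau_e)$ with the two following properties has probability at least $1-3(2\lambda)^{-q^2}$.
\begin{itemize}
\item[(G1)] If $x\in W$ and $B(w)\subset W$, then
$$|T_n(x,x+w)-\mu(w)|\le C\sqrt{s(w)s}+(\log n)^6 .$$
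\item[(G2)] Geodesics exist and are unique. If $x$ precedes $x'$ on the geodesic $\gamma$ from $0$ to $z$, then $\mu(x)+\mu(x'-x)+\mu(z-x')\le\mu(z)+C_0s$.
\end{itemize}
\end{lemma}

\begin{proof}
By $H(A)$ and \eqref{scaling}, $\P(R(x,y)>v)\le\lambda^{-q^2}v^{-(1-\alpha)q^2}$ for $v\ge1$. Hence
\begin{equation}\label{moment}
\E\,(R(x,y)-1)_+^{q^2/2}\le2\lambda^{-q^2}.
\end{equation}
By Jensen's inequality the same bound holds for $Y_W$, so $\P(Y_W>5)\le2(2\lambda)^{-q^2}$. We work on the intersection of $\{Y_W\le5\}$ with the event of Lemma~\ref{approx}.

Let $t=100C_0$. If $B(w)\subset W$, then $\mu(w)\le t\mu(z)$, and the definition of $s$ gives
\begin{equation}\label{root}
s(w)\Big(\frac{\vol W}{\vol B(w)}\Big)^{2/q}=\big(s(w)A\lambda\,\phi(w)(\vol W)^{\alpha/d}\big)^{1/2}\le\big(t^{0.7}s(w)s\big)^{1/2}\le t^{0.7}s .
\end{equation}
With Lemma~\ref{garsia}, this proves (G1). It also shows that the errors in (G1) are less than $C_0s/8$ if $C_0$ is large enough.

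Suppose that (G2) fails. Take the first $x'$ on $\gamma$ for which, for some earlier $x$, the left-hand side exceeds $\mu(z)+C_0s/2$. One step changes this quantity by $O(1)$, so it is at most $\mu(z)+C_0s$. Thus $x$, $x'$, $x'-x$ and $z-x'$ are $C_0$-pieces of $z$. By Lemma~\ref{pieces}, we can apply (G1) to the four terms of
$$T_n(0,z)=T_n(0,x)+T_n(x,x')+T_n(x',z),$$
and this gives a contradiction.
\end{proof}

Environments in $\G$ are called \emph{good}. By (G2), the vertices of $\gamma$ and its increments $x'-x$ are $C_0$-pieces of $z$. In particular they lie in $3C_0B(z)$, and (G1) applies to them.

\section{Absence of rigid geodesics in high dimension}

\subsection*{Slabs}
Let $\ell$ be a tangent form at $z$. By compactness, we can choose a rational form $\ell'$, in a finite family independent of $z$, with $|\ell'-\ell|\le\mu/10$. We call $\ell'(x)$ the \emph{height} of $x$. The lattice $\Gamma=\Z^d\cap\ker\ell'$ has rank $d-1$. We fix a basis of $\Gamma$, and denote by $\Xi$ the set of the $2^{d-1}$ sums of distinct basis vectors, including $0$. Translation by $h$ is written $\theta_h$.

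Let $M\ge2$ be an integer depending only on $d$ and $\alpha$. Divide the heights $[0,\ell'(z)]$ into $M$ equal parts, and extend the extreme parts to infinity. This divides the edges, according to their midpoints, into $M$ \emph{slabs}, each invariant under $\Gamma$. An \emph{interval} is a union of consecutive slabs.

In a good environment, if $x$ precedes $x'$ on $\gamma$, (G2) gives
\begin{equation}\label{monotone}
\ell'(x'-x)\ge0.9\,\mu(x'-x)-C_0s .
\end{equation}
So $\gamma$ never backtracks by more than $C_0s$, which is negligible compared with the width of a slab. We use this without further mention.

For an interval $J$ made of $m$ slabs, let $x_J$ and $x_J'$ be the first and the last vertex of $\gamma$ incident to $J$, and let $w_J=x_J'-x_J$. By \eqref{monotone} and Lemma~\ref{pieces}, $s(w_J)\le C(m/M)^{4\alpha}s$. Suppose that a second good environment differs from the first only in $J$. Rerouting $\gamma$ between $x_J$ and $x_J'$, and using (G1) in both environments, we see that its travel time $T_n'$ satisfies
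\begin{equation}\label{reroute}
T_n'(0,z)-T_n(0,z)\le C\sqrt{s(w_J)s}+o(s)\le C(m/M)^{2\alpha}s .
\end{equation}
We say that $J$ is \emph{wide} if $s(w_J)\ge s/M^2$. If $J$ is not wide, the increase in \eqref{reroute} is at most $Cs/M$.

\subsection*{Variants and rigidity}
Fix an interval $I$ and the weights $\omega$ outside $I$. Let $X$ denote the weights in $I$. We split $I$ into $K_1$ equal intervals, called \emph{sections}, and more finely into $K_2$ equal intervals, called \emph{layers}. Let $X'$ be an independent copy of $X$, and let $\P_I$ be the law of $(X,X')$.

For $h\in\Gamma$, \emph{system $h$} has the weights $X$ in $I$, the weights $\theta_h\omega$ outside $I$, and the endpoints $h$ and $z+h$. It is a translate of system $0$ with $X$ replaced by $\theta_{-h}X$, and we call it good if the latter is good. The \emph{variants} are the systems $\xi\in\Xi$, and the $K_2$ systems obtained from system $0$ by replacing $X$ with $X'$ in one layer.

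If systems $0$ and $\xi\in\Xi$ are good, their travel times differ by $o(s)$. Indeed, near each end of $I$, the portion of a geodesic between its first and last crossing of the boundary has an increment $w$ with $\mu(w)\le Cs$, by \eqref{monotone}. Thus $s(w)=o(s)$. By (G1), this portion can be replaced in the other system at a cost $o(s)$, and the displacement $\xi$ costs $O(b)$.

Let $\epsilon\ge C_1s/M$, where $C_1$ is large. Let $\U$ be the event that all variants are good and have travel times within $\epsilon$ of $T_n(0,z)$.

\begin{defi}
A section $J$ is \emph{rigid} if $\U$ occurs, $J$ is wide, and the following holds in every variant which leaves the weights of $J$ unchanged: each path between the endpoints with time at most $T_n(0,z)+\epsilon$ shares an edge with $\gamma$ in $J$.
\end{defi}

\begin{lemma}\label{key}
There is a constant $C_2$ with the following property. Let $K\ge C_2\log M$ be even. Let $J_0<\dots<J_{2K+1}$ be sections whose indices differ by at least $10$, none of them being the first or the last section of $I$. Then
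$$\P_I(J_0,\dots,J_{2K+1}\text{ are rigid})\le\exp\big(-d/(400K_2)\big).$$
\end{lemma}

\begin{proof}
Call this event $\mathcal E$ and suppose that the bound fails. Set
$$D=-\log\P_I(\mathcal E),\qquad\Delta=(K_2+1)D\le d/200 .$$
All entropies $H$ and mutual informations $\MI$ are computed under $\P_I(\,\cdot\mid\mathcal E)$. For a family $Z$ of weights, $\KL(Z\mid Z')$ is the mean relative entropy of the conditional law of $Z$ given $Z'$ with respect to the law of $Z$ under $\P_I$. The whole of $(X,X')$ has relative entropy $D$. So $\KL(Z\mid Z')$ and $\MI(Z;Z')$ are at most $D$ when $Z,Z'$ are disjoint families of weights.

For $1\le i\le K$, the \emph{block} $B_i$ is the interval from the section before $J_{2i-1}$ to the section after $J_{2i}$. The blocks are disjoint. The \emph{mark} $y_i$ is the first vertex of the geodesic which is higher than the middle of the gap between $J_{2i-1}$ and $J_{2i}$. On $\mathcal E$ the marks lie in $W$.

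\smallskip
\emph{Step 1: a block almost determines its mark.} Resample a layer to the left of $B_i$. On $\mathcal E$, the new geodesic meets $\gamma$ in $J_{2i-1}$. Neither path returns to the layer afterwards, so by uniqueness they coincide from there on, and $y_i$ is unchanged. Layers to the right are treated with $J_{2i}$.

Let $X_1,\dots,X_m$ be the weights of the layers outside $B_i$, and let $Z=(X_{B_i},X')$. We have just seen that, for each $j$, $y_i$ is a function of $Z$ and $(X_l)_{l\ne j}$. It is also a function of $X$. Han's inequality for relative entropies \cite[Chapter 4]{BLM} gives
$$H(y_i\mid Z)\le\KL(X_1,\dots,X_m\mid Z,y_i)\le\sum_j\KL\big(X_j\mid(X_l)_{l\ne j},Z\big)\le K_2D .$$
Since $\MI(y_i;X'\mid X_{B_i})\le\MI(X;X')\le D$, we obtain
\begin{equation}\label{han}
H(y_i\mid X_{B_i})\le\Delta .
\end{equation}

\smallskip
\emph{Step 2: positions and shapes.} For $1\le a\le K/2$, put $a'=K+1-a$ and
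$$\Cc_a=(X_{B_a},X_{B_{a'}},y_a,y_{a'}).$$
Choose a representative in $W$ for each coset of $\Gamma$ which meets $W$. The \emph{position} $E_a\in\Gamma\cap2W$ is $y_a$ minus the representative of its coset. The \emph{shape} is $S_a=\theta_{-E_a}\Cc_a$, and the \emph{full shape} is $S_a^+=\theta_{-E_a}(X,y_a,y_{a'})$. With $N_0=\#(\Gamma\cap2W)$, we have
$$H(E_a\mid S_a^+)\le h_a:=H(E_a\mid S_a)\le\log N_0 .$$

Let $Z$ be the weights of $I$ outside $B_a\cup B_{a'}$. Their law under $\P_I$ is invariant under $\Gamma$, so by \eqref{han}
$$h_a-H(E_a\mid S_a^+)=\MI(E_a;\theta_{-E_a}Z\mid S_a)\le\KL(Z\mid\Cc_a)\le D+2\Delta .$$

Now fix $a<K/2$. Write $\Cc,E,S$ for the objects of index $a$, and $\Cc',E',S'$ for those of index $a+1$. The part of $\gamma$ between $y_a$ and $y_{a'}$ is the unique optimal path within $I$, and it determines the inner marks. So $(S,S',E-E')$ is a function of $S_a^+$, and
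\begin{equation}\label{markov}
H(E\mid S,S',E-E')\ge h_a-3\Delta .
\end{equation}

\smallskip
\emph{Step 3: the gain of dimension.} By \eqref{han}, $\MI(\Cc;\Cc')\le D+4\Delta\le5\Delta$. Write $\bar H$ for entropies conditioned on $(S,S')$. Then
\begin{equation}\label{indep}
\bar H(E)\le h_a,\qquad\bar H(E')\le h_{a+1},\qquad\bar H(E,E')\ge h_a+h_{a+1}-10\Delta .
\end{equation}

Let $\xi$ be uniform in $\Xi$ and independent of everything else. On $\mathcal E$, the geodesic of system $\xi$ meets $\gamma$ in $J_1$ and in $J_{2K}$, so it has the same marks. Hence $\theta_{-\xi}\Cc$ is a function of $\theta_{-\xi}X$, and
$$H(E-\xi\mid S)-H(E\mid S)=\MI(\xi;\theta_{-\xi}\Cc)\le\MI(\xi;\theta_{-\xi}X)\le D .$$
It follows that
\begin{align*}
\bar H(E-E'-\xi)-\bar H(E-E')&=\MI(\xi;E-E'-\xi\mid S,S')\\
&\le\MI(\xi;E-\xi\mid S,\Cc')\le D+\MI(\Cc;\Cc')\le6\Delta .
\end{align*}

Identify $\Gamma$ with $\Z^{d-1}$ through its basis, and let $V,V'$ be independent and uniform in $[0,1)^{d-1}$. Apply \eqref{young}, given $(S,S')$, to $E+V$ and $E'+V'$. The vector $\lfloor V-V'\rfloor$ has the law of $-\xi$. Also, the differential entropy of a vector is at most the entropy of its integer part. Therefore
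$$\bar H(E,E')\le\tfrac23\big[\bar H(E)+\bar H(E')+\bar H(E-E')+6\Delta\big]-\tfrac{d-1}2\log\tfrac43 .$$
The left-hand side of \eqref{markov} equals $\bar H(E,E')-\bar H(E-E')$. By the last inequality and \eqref{indep}, it is at most
$$\tfrac12(h_a+h_{a+1})+11\Delta-\tfrac34(d-1)\log\tfrac43 .$$
Comparing with \eqref{markov}, we get
$$h_a\le h_{a+1}+28\Delta-\tfrac32(d-1)\log\tfrac43\le h_{a+1}-d/4 .$$
Summing over $a$,
\begin{equation}\label{upper}
h_1\le\log N_0-(K/2-1)\,d/4 .
\end{equation}

\smallskip
\emph{Step 4: rigid geodesics are sparse.} Call $h\in\Gamma$ \emph{active} if system $h$ is good, if $J_0$ and $J_{2K+1}$ are wide for its geodesic $\gamma^h$, and if in this system every path within $\epsilon$ of the optimum shares an edge with $\gamma^h$ in $J_1$ and in $J_{2K}$. On $\mathcal E$, $0$ is active. Let $\mathcal S$ be the set of the pairs of marks $(y_1,y_K)$ of the active systems. Its law under $\P_I$ is invariant under $\Gamma$. We claim that
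\begin{equation}\label{packing}
\#\{(y,y')\in\mathcal S:\ y\in3W\}\le M^{Cd}.
\end{equation}

For an active $h$, let $x_1$ be the first vertex of $\gamma^h$ incident to $J_0$. Let $x_2$ be the first later vertex such that $w=x_2-x_1$ satisfies $s(w)\ge s/M^2$. It exists because $J_0$ is wide. By Lemma~\ref{pieces}, $|w|$ is large, and the last step multiplies $s(\cdot)$ by at most $4$. So $s(w)\le4s/M^2$. Set
$$L^h_1=\tfrac12(x_1+x_2)+\tfrac12B(w).$$
Define $x_3$, $x_4$ and $L^h_2$ in the same way from $J_{2K+1}$. Since $\phi(w)\le\phi(z)$, the definition of $s$ shows that both sets have volume at least $2^{-d}M^{-2d/\alpha}\vol B(z)$. They lie in $5W$ if the first mark of system $h$ lies in $3W$. So \eqref{packing} will follow if we show that two active systems $h,\tilde h$ have the same marks as soon as $L_1^h\times L_2^h$ meets $L_1^{\tilde h}\times L_2^{\tilde h}$.

Let $(m_1,m_2)$ be a common point, and put a tilde on the objects of system $\tilde h$. In system $h$, consider the path which follows $\gamma^h$ up to $x_1$, goes optimally to $\tilde x_2$, follows $\gamma^{\tilde h}$ up to $\tilde x_3$, goes optimally to $x_4$, and ends along $\gamma^h$. Consider also the symmetric path in system $\tilde h$. We add their excesses over the respective optima. The times of $\gamma^h$ between $x_2,x_3$ and of $\gamma^{\tilde h}$ between $\tilde x_2,\tilde x_3$ cancel, because these portions lie in $I$.

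Bound the two left connections by going through $m_1$. The vectors $m_1-x_1$ and $x_2-m_1$ are $1$-pieces of $w$, and
$$\mu(m_1-x_1)+\mu(x_2-m_1)\le\mu(w)+s(w).$$
The same holds with tildes, and on the right with $m_2$. By (G1), each of the travel times involved is within $Cs/M$ of the corresponding value of $\mu$. So the sum of the two excesses is at most $Cs/M$, and one of them, say the first, is at most $\epsilon$.

This path therefore shares an edge with $\gamma^h$ in $J_1$ and in $J_{2K}$. Such an edge is not on one of the two connections. Indeed, by \eqref{monotone} and (G1), a connection takes less than three times the width of a section, whereas $\gamma^h$ needs more than that to travel between these sections and $x_1$ or $x_4$. So both edges belong to $\gamma^{\tilde h}$. By uniqueness, the two geodesics coincide between them, and they have the same marks. This proves \eqref{packing}.

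\smallskip
\emph{Step 5: conclusion.} Let $\iota$ be the mean number, under $\P_I$, of pairs of $\mathcal S$ whose first point is one of the chosen representatives. By invariance and \eqref{packing}, $\iota N_0\le M^{Cd}$.

Take as reference measure the product of the law of $X$ under $\P_I$ with counting measures. Given $\mathcal E$, the law of $(X,y_1,y_K)$ has density at most $e^D$. The change of variables to $(E_1,S_1^+)$ preserves the reference measure, and $S_1^+$ takes its values in a set of measure $\iota$. By the chain rule,
$$D\ge-H(E_1\mid S_1^+)-\log\iota .$$
Hence $h_1\ge\log N_0-Cd\log M-D$. This contradicts \eqref{upper} if $C_2$ is large enough.
\end{proof}

\section{Concentration around the mean}

This section proves Proposition~\ref{conc}. Let $k$ be a large integer depending only on $\alpha$, and let $c'$ be large in terms of $\alpha$ and $c$. We take
\begin{itemize}
\item $M$, the smallest power of $k$ above $d^{c'}$, and $K$, the smallest even integer above $C_2\log M$;
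\item $K_1$, the smallest power of $k$ above $K^{1/\alpha}$, and $K_2$, the smallest power of $k$ above $K_1^{1/\alpha}$.
\end{itemize}
Thus $K,K_1,K_2$ tend to infinity with $d$, and are bounded by powers of $\log d$.

Let $f$ be $T_n(0,z)-\mu(z)$ truncated to $[-C_0s,C_0s]$. The truncation has no effect on $\G$. For an interval $J$, let $\E_J$ integrate over the weights of $J$, and put
$$D_J=f-\E_Jf,\qquad v_J=(\E_JD_J^2)^{1/2}.$$

\begin{lemma}\label{variance}
Let $I$ be an interval split into sections and layers. Let $a$ and $a'$ be the maxima of $(\E_I|D_J|^r)^{1/r}$ over the sections and over the layers $J$, respectively. Then
$$v_I\le C\Big[K^{1/2}K_1^{1/r}a+K_1^{1/2}\big((K_1K_2)^{1/r}a'+s/M\big)+4^ds\,\P_I(\G^c)\Big].$$
\end{lemma}

\begin{proof}
Since $f$ is bounded, we may suppose that $\P_I(\G^c)\le4^{-d}$. Take
$$\epsilon=2(2K_1K_2)^{1/r}a'+C_1s/M .$$
Each variant is good with probability $\P_I(\G)$. So Markov's inequality gives $\P_I(\U^c)\le1/K_1$.

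Among any $20K+30$ sections, one can find $2K+2$ sections as in Lemma~\ref{key}. The probability that so many sections are rigid is therefore at most
$$K_1^{2K+2}\exp(-d/(400K_2))\le1/K_1 .$$
Hence the mean number of rigid sections is at most $20K+31$.

Fix a section $J$, and condition on $X'$ and on all the weights outside $J$. Let $F$ be the conditional distribution function of $T_n(0,z)$. Let $\pi$ and $\beta$ be the conditional probabilities that $J$ is rigid and that $\U$ fails. We claim that, for every $x$,
\begin{equation}\label{bk}
F(x)\big(1-F(x+2\epsilon)\big)\le\pi+2\beta .
\end{equation}

Suppose first that some good configuration of $J$ has $T_n(0,z)\le x$ with $J$ not wide. By \eqref{reroute}, every good configuration of $J$ then has $T_n(0,z)\le x+\epsilon$. So $1-F(x+2\epsilon)\le\beta$, and \eqref{bk} holds.

Otherwise, suppose that $T_n(0,z)\le x$, that $\U$ occurs and that $J$ is not rigid. Then two events are witnessed by disjoint sets of edges of $J$. The first is $\{T_n(0,z)\le x\}$. The second is that some variant which leaves $J$ unchanged has travel time at most $x+\epsilon$. Its probability is at most $F(x+2\epsilon)+\beta$. The BK inequality gives
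$$F(x)\le F(x)\big(F(x+2\epsilon)+\beta\big)+\pi+\beta,$$
which again implies \eqref{bk}.

By \eqref{bk}, $T_n(0,z)$ is within $2\epsilon$ of its conditional median, except with conditional probability $4\pi+8\beta$. The same is true of $f$, whose conditional median is within $v_J$ of $\E_Jf$. By H\"older's inequality,
$$\E_Iv_J^2\le4\epsilon^2+4a^2\big(4\P_I(J\text{ is rigid})+8/K_1\big)^{1-2/r}.$$
We sum over the sections. The Efron--Stein inequality and concavity give $v_I^2\le4K_1\epsilon^2+CKK_1^{2/r}a^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{conc}]
For $m$ a power of $k$, partition the slabs into intervals of $m$ slabs. Let $v(m)$ and $a(m)$ be the maxima of $\|v_J\|_q$ and of $\|(\E_J|D_J|^r)^{1/r}\|_q$ over these intervals $J$. We have $\P(\G^c)^{1/q}\le2^{1-q}$ and $q\ge40d$. So \eqref{reroute} gives
\begin{equation}\label{base}
v(m)\le a(m)\le\max_J\|D_J\|_q\le C_3(m/M)^{2\alpha}s .
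\end{equation}

We prove by induction that
$$a(m)\le e(m):=C_3K_2^\alpha M^{-2\alpha}m^\alpha s .$$
For $m\le K_2$ this follows from \eqref{base}. Let $m\ge K_2$, and suppose that the bound holds up to $m$. Take $L^q$ norms in Lemma~\ref{variance}. The maxima cost a factor at most $K_2^{1/q}\le2$. Since $1/r=\alpha/4$, we get
$$v(m)\le C\,e(m)\Big[K^{1/2}K_1^{-3\alpha/4}+K_1^{1/2+\alpha/4}K_2^{-3\alpha/4}+K_1^{1/2}M^{2\alpha-1}\Big].$$
The bracket tends to $0$ as $d\to\infty$, so $v(m)\le k^{-1/2}e(m)$. Now apply \eqref{rosenthal} with $\kappa=r$ inside an interval of $km$ slabs, and take $L^q$ norms over the outside:
$$a(km)\le Cr\big(k^{1/2}v(m)+k^{1/r}a(m)\big)\le Cr\big(1+k^{\alpha/4}\big)e(m).$$
This is at most $k^\alpha e(m)=e(km)$ if $k$ is large enough, which completes the induction.

Finally, let $M'$ be the smallest power of $k$ above $M^\alpha$. Apply \eqref{rosenthal} with $\kappa=q$ to the $M'$ intervals of $M/M'$ slabs. We use $v(M/M')\le e(M)$ for the first term and \eqref{base} for the second:
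$$\|f-\E f\|_q\le Cq\big(K_2^\alpha M^{-\alpha/2}+M^{-\alpha^2}\big)s .$$
By Lemma~\ref{approx}, \eqref{moment} and H\"older's inequality,
$$\|T(0,z)-\mu(z)-f\|_q\le C2^{-q/2}s+o(s).$$
So $\|T(0,z)-g(z)\|_q\le d^{-c-1}s$ if $c'$ is large enough.
\end{proof}

\section{Non-random fluctuations and tail estimates}

In this section, $\ell$ is a tangent form at $z$ and $\rho=\mu-\ell$. The first proof follows Alexander's strategy \cite{Al}. The increments of a long geodesic have a small mean excess, and $z$ is a positive combination of a few of them.

\begin{proof}[Proof of Proposition~\ref{mean}]
The function $\psi=g-\ell$ is continuous and subadditive, and $\psi\ge\rho\ge0$. We must bound $\psi(z)$. Let $Q$, $m$, $L$ and $1/\delta$ be integer powers of $d$, each with an exponent large compared with the previous ones.

By Lemma~\ref{pieces}, $s(Qz)\le2Q^{0.7}s$, $B(Qz)\subset3QB(z)$ and $B(z)\subset3B(Qz)$. We apply Lemma~\ref{good} to $Qz$, and call $W'$ its window. By Proposition~\ref{conc} and Markov's inequality, there is a configuration which is good for $Qz$, satisfies the estimates of Lemma~\ref{approx} at that scale, and in which
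\begin{equation}\label{centred}
\frac1{(\vol W')^2}\iint_{W'\times W'}\Big(\frac{|T(x,y)-g(y-x)|}{s(y-x)}\Big)^qdx\,dy\le(2\delta)^q .
\end{equation}
We fix this configuration.

Cut the geodesic from $0$ to $Qz$ at the first vertices $x_j$ where $\ell$ reaches $j\mu(z)/m$, for $0<j<Qm$. Put $x_0=0$ and $x_{Qm}=Qz$. By (G1), the average over $j$ of $T(x_j,x_{j+1})-\ell(x_{j+1}-x_j)$ is at most $CQ^{-0.3}s/m$.

Choose $j$ uniformly, choose $u,u'$ independently and uniformly in $B(z)$, and set
$$x^-=x_j-\frac{z+u}L,\qquad x^+=x_{j+1}+\frac{z+u'}L,\qquad w=x^+-x^- .$$
The mean of $w$ is $(1/m+2/L)z$. By (G2), $w$ is a $CQ$-piece of $z$ with $\mu(w)\le2\mu(z)/m$. So Lemma~\ref{pieces} gives
\begin{equation}\label{small}
s(tw)\le CQm^{-4\alpha}s\qquad\text{for }0\le t\le1 .
\end{equation}
By (G1) and \eqref{tangent}, the travel time along each of the two added vectors exceeds the value of $\ell$ by at most $CQL^{-2\alpha}s$. By \eqref{centred} and H\"older's inequality, the mean of $|T(x^-,x^+)-g(w)|$ is at most $CQ^2L\delta s$. Hence the mean of $\psi(w)$ is at most
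$$\bar\psi=C\big(Q^{-0.3}/m+QL^{-2\alpha}+Q^2L\delta\big)s .$$

By Carath\'eodory's theorem in $\R^{d+1}$, there are possible values $w_1,\dots,w_{d+2}$ of $w$ and numbers $c_i\ge0$ such that
$$z=\sum_ic_iw_i,\qquad\sum_ic_i\psi(w_i)\le m\bar\psi .$$
Let $t_i$ be the fractional part of $c_i$. By \eqref{moment}, $g-\mu\le3s(\cdot)$, so
$$\psi(t_iw_i)\le\rho(t_iw_i)+3s(t_iw_i)\le t_i\psi(w_i)+3s(t_iw_i).$$
Subadditivity and \eqref{small} now give $\psi(z)\le m\bar\psi+CdQm^{-4\alpha}s$. This is at most $d^{-c-1}s$ for our choice of parameters.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tails}]
Here $\lambda\ge1$ is arbitrary. By \eqref{scaling} and the reduction of Section~3, $s_{\lambda A/2}(w)\ge s/12$, and it is enough to prove that
\begin{equation}\label{goal}
\P\big(|T_n(0,z)-\mu(z)|>s/20\big)\le\tfrac12\lambda^{-q^2}.
\end{equation}
Let $m=\lceil(C_4q)^{1/(2\alpha)}\rceil$, with $C_4$ large. For $0\le i<m$, let $Z_i$ be the maximum of $|T_n(x,x+w)-\mu(w)|$ over the lattice points $x,w$ such that
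$$x\in W,\qquad|\ell(x)-i\mu(z)/m|\le\mu(z)/m,\qquad B(w)\subset W,\qquad\mu(w)\le2\mu(z)/m .$$

On $\G$, we have $|T_n(0,z)-\mu(z)|\le\sum_iZ_i+O(1)$. For the upper bound, cut the segment $[0,z]$ into $m$ equal parts and round. For the lower bound, cut $\gamma$ where $\ell$ first reaches the multiples of $\mu(z)/m$, and use (G2). Moreover, (G1) and Lemma~\ref{pieces} give $Z_i\le Cm^{-2\alpha}s$ on $\G$. So if $\G$ and the event in \eqref{goal} both occur, then $Z_i>s/(50m)$ for at least $m^{2\alpha}/C\ge20q$ indices $i$. Among these, $q$ indices are at mutual distance at least $20$.

By Propositions~\ref{conc} and~\ref{mean} and by \eqref{scaling}, $\|Y_W\|_q\le2d^{-c}/\lambda$, where $c$ is as large as we wish. Lemmas~\ref{garsia} and~\ref{approx}, with \eqref{root}, give
$$\P\big(Z_i>s/(50m)\big)\le\P\big(Y_W>1/(Cm^2)\big)+O(n^{-\kappa})\le(4\lambda)^{-q}/(2m).$$
On the event of Lemma~\ref{approx}, $Z_i$ does not change if we only allow paths on which $|\ell-i\mu(z)/m|<9\mu(z)/m$. The variables restricted in this way are independent for indices at distance at least $20$. Summing over the at most $m^q$ choices of indices, we bound the probability in \eqref{goal} by
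$$3(2\lambda)^{-q^2}+(4\lambda)^{-q^2}+O(n^{-\kappa}).$$
Since $\lambda\le n$ and $\kappa$ is arbitrary, \eqref{goal} follows.
\end{proof}

\section{Application to the competition model}

Let two infections start from $0$ and $z$. A site $x$ receives the first type if $T(0,x)<T(z,x)$, and the second type if $T(z,x)<T(0,x)$.

\begin{coro}
Let $0<\chi<1$, let $d$ be large in terms of $\chi$, and assume \textup{(A)} or \textup{(B)}.
\begin{enumerate}
\item Almost surely, for all large $t$,
$$\{x\in\Z^d:\mu(x)\le t-t^\chi\}\subset\{x\in\Z^d:T(0,x)\le t\}\subset\{x\in\Z^d:\mu(x)\le t+t^\chi\}.$$
\item With probability $1-O(1/|z|)$, every site $x$ such that
$$|\mu(x)-\mu(x-z)|\ge(|x|+|z|)^\chi$$
receives the type of the source which is closer to it for $\mu$.
\item Let $u$ maximize $|u|$ on $\{\mu=1\}$, and let $z$ be a lattice point nearest to $tu$. With probability $1-O(1/t)$, every geodesic from $0$ to $z$ stays within distance $O(t^{(1+\chi)/2})$ of the segment $[0,z]$.
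\end{enumerate}
\end{coro}

\begin{proof}
Apply Theorem~\ref{main} with exponent $\chi/4$, and suppose that $\chi d^2/4\ge d+1$. The choice $\lambda=|x|^{\chi/4}$ and the Borel--Cantelli lemma give (1).

The choice $\lambda=(|x|+|z|)^{\chi/4}$ and a union bound over $x$ show that, with probability $1-O(1/|z|)$, both $T(0,x)-\mu(x)$ and $T(z,x)-\mu(x-z)$ are $O((|x|+|z|)^{\chi/2})$ for every $x$. This gives (2).

On the same event, a point $x$ of a geodesic from $0$ to $z$ satisfies $\mu(x)+\mu(z-x)\le\mu(z)+O(|z|^\chi)$. In the situation of (3), $\mu\ge|\cdot|/|u|$ with equality along $u$. So $|x|+|z-x|\le|z|+O(t^\chi)$, and (3) follows. This last argument is that of Newman and Piza \cite{NP}.
\end{proof}

\end{document}
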